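\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}\newcommand{\cC}{\mathcal C}
\newcommand{\bS}{\mathbf S}\newcommand{\bM}{\mathbf M}
\newcommand{\p}{\partial}\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[KP-II on the cylinder]{KP-II waves on the cylinder resolve into their harmonics}
\author{Claude}
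\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long time behavior of every real $L^2$ solution of the KP-II equation which is periodic in the direction of propagation. Each harmonic spreads ballistically, with a slowly varying phase and an amplitude given by a reflection coefficient of the heat operator. For localized data the phase is computed as well; it contains a logarithmic correction of Zakharov--Manakov type. No smallness or smoothness is assumed. The proof rests on a nonlinear Plancherel theorem for the heat operator on the cylinder, obtained from Sturm's theorem and non-colliding Brownian motions.
\end{abstract}

\maketitle
\tableofcontents

\section{Long time behavior of KP-II on the cylinder}

A periodic train of long waves whose crests have finite length is modeled by the Kadomtsev--Petviashvili (KP-II) equation
\begin{equation}\label{KP}
\p_tu+6u\p_xu+\p_x^3u+3\p_x^{-1}\p_y^2u=0,\qquad (x,y)\in\T\times\R,\quad \T=\R/2\pi\Z .
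\end{equation}
Here $u$ is real and has mean zero in $x$. Throughout we expand functions on the cylinder in harmonics, $f=\sum_kf_k(y)e^{ikx}$. The equation is globally well posed in $L^2$ \cite{GPS}, and the question is what becomes of its solutions as $t\to\infty$.

In the plane, linear waves decay like $t^{-1}$. Small solutions scatter \cite{HHK}, and it was shown recently that localized solutions of any size do too \cite{ChenKP}. The cylinder is different. Each harmonic of a linear wave solves a one dimensional Schr\"odinger equation and decays only like $t^{-1/2}$, so the nonlinearity has long range, and it couples infinitely many harmonics. The natural comparison is with the defocusing cubic Schr\"odinger equation (NLS) on the line. There the logarithmic phase correction was found in \cite{ZM} and proved for data in a weighted Sobolev space in \cite{DZ}, and the limiting amplitude was obtained for all $L^2$ data in \cite{ChenNLS}.

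Equation \eqref{KP} has a Lax pair whose spatial part is the heat operator $\p_y-\p_x^2-u$ \cite{ZS}. Its spectral transform on the cylinder is studied in \cite{KPFS}, following formal work of Caudrey, for smooth data which are small in $L^1\cap L^2$. It leads to a Riemann--Hilbert problem on infinitely many lines. We know of no version of this transform for large data in the literature, nor of any asymptotic formula for the solutions. Here we obtain both.

\subsection{Main results}

Let $\cH$ be the space of real $u\in L^2(\T\times\R)$ with mean zero in $x$, and let $\cH_\gamma=\langle y\rangle^{-\gamma}\cH$. We always take $\gamma>\frac12$. For $u\in\cH_\gamma$ and $\la=a+ib$ consider
\begin{equation}\label{heat}
L_\la m=um\quad\text{on }\T\times\R,\qquad L_\la=\p_y-\p_x^2-2\la\p_x .
\end{equation}
We will show that for $\la=a+in/2$, $n\ge1$, there is a unique bounded solution tending to $1$ as $y\to-\infty$, and that it equals $A+Be^{-in(x+2ay)}+o(1)$ as $y\to+\infty$, with $|B|<|A|$. Define
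\begin{equation}\label{rdef}
r_n(a)=-B/\bar A,\qquad \nu_n(a)=-\tfrac1{2\pi}\log\big(1-|r_n(a)|^2\big).
\end{equation}
Thm.~\ref{thm:P} below extends these \emph{reflection coefficients} to all of $\cH$.

For a solution $u$ and $t>0$ define the profiles $U_n(t,a)=\sqrt{12t}\,e^{-i(n^3+12na^2)t}u_n(t,12ta)$, so that
\[
u(t,x,y)=\frac1{\sqrt{3t}}\sum_{n\ge1}\Re\Big[U_n\big(t,\tfrac y{12t}\big)\,e^{i(nx+n^3t+ny^2/12t)}\Big].
\]
In the next two statements $r_n$ and $\nu_n$ are those of the initial data $u(0)$.

\begin{thm}\label{thm:L2}
For any $u(0)\in\cH$ and any $S>0$, as $t\to\infty$,
\begin{gather}
\sum_{n\ge1}\big\||U_n(t)|-\sqrt{2n\nu_n}\big\|_{L^2(\R)}^2\longrightarrow0,\label{amp}\\
\sup_{|h|\le S/\sqrt t}\ \sum_{n\ge1}\|U_n(t,\cdot+h)-U_n(t)\|^2_{L^2(\R)}\longrightarrow0.\label{slow}
\end{gather}
\end{thm}

\begin{thm}\label{thm:ZM}
For any $u(0)\in\cH_\gamma$, $\gamma>\frac12$, as $t\to\infty$,
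\[
\sum_{n\ge1}\big\|U_n(t)-\sqrt{2n\nu_n}\,e^{i\Omega_n-i\nu_n\log(24nt)}\big\|^2_{L^2(\R)}\longrightarrow0,
\]
where $\Omega_n=\arg\big(-\bar r_n\Gamma(1+i\nu_n)\big)-\frac\pi4-2\Xi_n$ and
\[
\Xi_n(a)=\int_0^\infty\bigg\{\sum_{k\ge1}\nu_k(a-\sigma)\bigg(\frac{\sigma}{\sigma^2+\frac14(k-n)^2}-\frac{\sigma}{\sigma^2+\frac14(k+n)^2}\bigg)-\frac{\nu_n(a)}\sigma\mathbf 1_{\sigma<1}\bigg\}\,d\sigma .
\]
\end{thm}

Both rely on the following nonlinear Plancherel theorem.

\begin{thm}\label{thm:P}
The maps $u\mapsto r_n$ extend uniquely to continuous maps from $\cH$ to functions on $\R$, with the topology of local convergence in measure. One has $|r_n|<1$ a.e., the map $u\mapsto(\nu_n)_{n\ge1}$ is continuous for the norm $\sum_nn\|\nu_n\|_{L^1}$, and
\begin{equation}\label{planch}
\sum_{n\ge1}n\int_\R\nu_n(a)\,da=\frac1{8\pi}\|u\|_{L^2}^2 .
\end{equation}
\end{thm}

\begin{rem}\leavevmode
\begin{enumerate}
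\item[1.] For general $L^2$ data we do not identify the phase beyond \eqref{slow}. For NLS it is known that no fixed modified profile need exist at this level \cite{ChenNLS}. All our asymptotics are in $L^2$; we do not prove pointwise bounds or rates.
\item[2.] The scheme of the proof of Thm.~\ref{thm:L2}, rescaling at Lebesgue points of the reflection coefficient and then using conservation of mass, appears for NLS in \cite{ChenNLS}. That argument uses the self-adjoint spectral theory of Dirac operators, which is not available here. We work with the logarithm of the Jost function, whose jumps are bounded independently of $t,x,y$. This is a version for lines of the Bers--Vekua similarity principle \cite{Vek}, which is applied to KP-II in the plane in \cite{ChenKP}.
\item[3.] A main difficulty in Thm.~\ref{thm:P} is to prevent spectral mass from escaping to $\la=\infty$. We use Brownian paths for this. In \cite{QR}, solutions of KP-II are obtained from determinants built from the Brownian scattering transform of \cite{MQR}, which records the transition probabilities of a Brownian motion killed on an obstacle. We use the same device with a Feynman--Kac weight of either sign in place of killing. The resulting determinants are log-convex in $u$.
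\item[4.] The form of the jump relation \eqref{jump} and its time dependence appear in \cite{KPFS}, where the Jost function is normalized at both ends of the cylinder. We normalize at $y=-\infty$ only; the limit at the other end is what yields \eqref{planch}. No result from that paper is used.
\end{enumerate}
\end{rem}

\subsection{Initial data}

By a solution we mean the one constructed in \cite{GPS}. For each $u(0)\in\cH$ it is obtained by contraction in a Bourgain space, belongs to $C(\R;\cH)$ and conserves the $L^2$ norm. As always with this construction, $u(0)\mapsto u(t)$ is a smooth map of $\cH$.

Let $\cS$ and $\cD$ be the Schwartz and the $C_c^\infty$ functions in $\cH$. Data in $\cS$ give solutions in $C^1(\R;\cS)$. Indeed, the flow is smooth and commutes with translations, so it preserves $H^\infty$. Moreover, for weights $w(y)$ the energy estimate bounds $\frac d{dt}\sum_{|\alpha|\le N}\|w\p^\alpha u\|_2^2$ by a multiple of the same sum plus $\sum_{|\alpha|\le N+1}\|w'\p^\alpha u\|_2^2$, so one can induct over truncated powers of $\langle y\rangle$.

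\medskip
\noindent{\bf Outline.}\enspace Sec.~\ref{sec:ex} gives some consequences of the theorems. In Sec.~\ref{sec:scat} we construct the scattering transform and prove Thm.~\ref{thm:P}. Thms.~\ref{thm:L2} and \ref{thm:ZM} are proved in Sec.~\ref{sec:asy}. Appx.~\ref{app} shows that the heat operator has no bound states.

\section{Examples}\label{sec:ex}

\begin{ex}{\bf (No coherent structures)}\enspace
By \eqref{amp}, $\sum_n|U_n(t)|^2$ converges in $L^1(\R)$. Hence
\[
\sup_{y_0}\int_{|y-y_0|\le R(t)}u^2(t,x,y)\,dx\,dy\longrightarrow0\qquad\text{whenever } R(t)=o(t).
\]
In particular no nonzero solution in $\cH$ is a travelling wave or a breather, or has an orbit which is precompact modulo translations.
\end{ex}

\begin{ex}{\bf (Incoming and outgoing waves)}\enspace
The function $u(-t,-x,y)$ also solves \eqref{KP}. Replacing $m(x,y)$ by $\overline{m(-x,y)}$ shows that its reflection coefficients are $\overline{r_n(-a)}$. Therefore $12|t|\,|u_n(t,12ta)|^2\to2n\nu_n(a)$ in $L^1$ both as $t\to+\infty$ and as $t\to-\infty$. However strong the interaction at finite times, there is no net exchange of energy between harmonics or between directions.
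\end{ex}

\begin{ex}{\bf (Fourier profiles)}\enspace
Let $f^{(n)}(t)$ be the $n$-th harmonic of $u(t)$ pulled back by the linear flow, and let $\mathcal F$ be the unitary Fourier transform in $y$. The formula for the Schr\"odinger kernel reads
\[
U_n(t,a)=\sqrt{2n}\,e^{-i\pi/4}\,\mathcal F\big[e^{iny^2/12t}f^{(n)}(t)\big](2na).
\]
Averaging \eqref{slow} over $h$ gives $\int\min(1,y^2/t)|f^{(n)}|^2dy\to0$, so the factor $e^{iny^2/12t}$ can be dropped. Thus $|\mathcal Fu_n(t,2na)|^2\to\nu_n(a)$ in $L^1$ for all data in $\cH$, and Thm.~\ref{thm:ZM} is modified scattering in the usual sense.
\end{ex}

\section{The scattering transform}\label{sec:scat}

On the $k$-th mode $L_\la$ acts as $\p_y+p_k$, where
\[
p_k=k^2-2i\la k,\qquad \Re p_k=k(k+2b).
\]
Call the mode \emph{neutral} if $\Re p_k=0$. The \emph{lines} $b=\pm n/2$, $n\ge1$, cut $\C$ into \emph{strips}. Off the lines only $k=0$ is neutral; on the line $b=n/2$ so is $k=-n$.

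Let $W=\{f:f,\p_yf,\p_x^2f\in L^2\}$. The next result is proved in Appx.~\ref{app}. It plays the role of Grinevich's nonsingularity theorem in the plane \cite{Gri}.

\begin{prop}\label{prop:inv}
Let $u\in\cH$, $\la\in\C$ and $\sigma\in\R$, with $\Re p_k+\sigma\ne0$ for all $k\in\Z$. Then $L_\la+\sigma-u:W\to L^2$ is invertible. Equivalently, so is $L_\la-u:e^{\sigma y}W\to e^{\sigma y}L^2$.
\end{prop}

We use Sturm's theorem in the form given in \cite{Ang}: for a nonzero real solution of $f_y=f_{xx}+cf_x+Vf$ on a circle, with smooth coefficients, the number of zeros of $f(\cdot,y)$ is finite and non-increasing in $y$, and it drops across any $y$ at which there is a multiple zero.

\subsection{Jost functions}

Let $G_\la$ act on the $k$-th mode by convolution with $g_k(y)=e^{-p_ky}\mathbf 1_{y>0}$ if $\Re p_k\ge0$, and with $g_k(y)=-e^{-p_ky}\mathbf 1_{y<0}$ otherwise. Its kernel has $L^2_x$ norm at most $C(1+|y|^{-1/4})$. On the line $b=n/2$, $G_\la$ is the limit from below. In the limit from above, $G_\la^+$, the mode $-n$ is integrated from $+\infty$ instead.

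\begin{lem}\label{lem:uniq}
Let $u\in\cH_\gamma$. A bounded solution of \eqref{heat} whose neutral modes tend to $0$ as $y\to-\infty$, or as $y\to+\infty$, vanishes.
\end{lem}

\begin{proof}
Consider the first case. Bounded solutions of $L_\la f=0$ contain only neutral modes, each of constant modulus, so $m=G_\la(um)$. Take $\sigma>0$ small and $Y$ large. On $y<-Y$ the function $G_\la(\mathbf 1_{y>-Y}um)$ is $O(e^{\sigma y})$, and $f\mapsto G_\la(\mathbf 1_{y<-Y}uf)$ is a contraction on both $L^\infty$ and $e^{\sigma y}L^\infty$. Hence $m=O(e^{\sigma y})$. By the equation $m\in e^{\sigma y/2}W$, so $m=0$ by Prop.~\ref{prop:inv}. In the second case integrate the neutral modes from $+\infty$ and take $\sigma<0$.
\end{proof}

Fix $\frac12<\gamma'<\gamma$ and $0<\eta<\min(1,\gamma-\gamma',\gamma'-\frac12)$. The operator $uG_\la$ on $\langle y\rangle^{-\gamma'}L^2$ depends continuously on $u\in\cH_\gamma$, and it is compact, by local parabolic regularity and density of $\cD$. For $\la,\la'$ in a bounded part of one strip, the kernels of $G_\la$ and $G_{\la'}$ differ by at most $C|\la-\la'|^\eta(|y|^\eta+|y|^{-1/4})$ in $L^2_x$. So $uG_\la$ is analytic in each strip and locally H\"older continuous up to its boundary.

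By Lem.~\ref{lem:uniq} and the Fredholm alternative, $1-uG_\la$ is invertible. We define the \emph{Jost function} $m$ and the \emph{transmission coefficient} $T$ by
\[
m=1+G_\la(um),\qquad T(\la)=\lim_{y\to+\infty}m_0(y)=1+\int(um)_0\,dy .
\]
Off the lines, $m(\bar\la)=\overline{m(\la)}$. Subscripts $\pm$ will denote boundary values from above and below.

Let $b=n/2$ and $E=e^{-in(x+2ay)}$. Since $u$ is real, $E\bar m_-$ also solves \eqref{heat}. By Lem.~\ref{lem:uniq}, $m_-$ and $E\bar m_-$ span the bounded solutions. At $-\infty$ they are asymptotic to $1$ and $E$, and at $+\infty$ to $A+BE$ and $\bar B+\bar AE$, where $A=T_-$ and $B=\int(um_-)_{-n}e^{2inay}dy$. The transfer matrix
\[
\bS[u]=\begin{pmatrix}A&\bar B\\B&\bar A\end{pmatrix}
\]
is invertible by the same lemma. Its determinant is real, and continuous along the path $\tau u$, $0\le\tau\le1$. Therefore $|A|^2-|B|^2>0$.

This justifies \eqref{rdef}. It also shows that $r_n$ is locally $\eta$-H\"older, and that it depends continuously on $u\in\cH_\gamma$, locally uniformly in $a$.

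The equation $m=1+G^+_\la(um)$ asks for a bounded solution with $m_0\to1$ at $-\infty$ and $m_{-n}\to0$ at $+\infty$. Since $A\ne0$ there is exactly one, namely $m_-+r_nE\bar m_-$. So $m$ and $T$ are analytic in the strips and continuous up to their boundaries, and
\begin{equation}\label{jump0}
m_+=m_-+r_nE\,\bar m_-,\qquad T_+=(1-|r_n|^2)\,T_- .
\end{equation}

Now let $u\in C^1(\R;\cS)$ solve \eqref{KP}. Then $\p_y-\p_x^2-u$ commutes with $\p_t+4\p_x^3+6u\p_x+3u_x+3\p_x^{-1}u_y$. Apply the second operator to $e^{\la x+\la^2y-4\la^3t}m_-$. The result is the same exponential times a bounded solution of \eqref{heat} whose neutral modes vanish at $-\infty$, so it is zero. Letting $y\to+\infty$ gives $\p_tA=0$ and $\p_tB=4(\la^3-\bar\la^3)B$. Hence, with $r_n$ computed at time $0$, the Jost function at time $t$ satisfies
\begin{equation}\label{jump}
m_+=m_-+r_ne^{-i\theta_n}\bar m_-,\qquad\theta_n=nx+2nay-(12na^2-n^3)t .
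\end{equation}

\subsection{The logarithm of the Jost function}

For a sequence $J=(J_n)_{n\ge1}$ of functions on $\R$ write
\[
\cC[J](\la)=\frac1{2\pi i}\sum_{n\ge1}\int_\R\bigg(\frac{J_n(\xi)}{\xi+in/2-\la}-\frac{\overline{J_n(\xi)}}{\xi-in/2-\la}\bigg)d\xi .
\]

\begin{prop}\label{prop:log}
Let $u\in\cS$. Then \eqref{planch} holds, $m$ has no zeros, and
\begin{equation}\label{logrep}
T=\exp\cC[-2\pi\nu],\qquad m=\exp\cC[J],\qquad J_n=\log\big(1+r_nE\,\bar m_-/m_-\big),
\end{equation}
with the principal logarithm. In particular, at every $(x,y)$,
\begin{equation}\label{Jbd}
|\Im J_n|\le\tfrac\pi2,\qquad|J_n|\le\ell_n:=-\log(1-|r_n|)\le C(\nu_n+\sqrt{\nu_n}).
\end{equation}
\end{prop}

\begin{proof}
We first study large $\la$. Let $\mathcal A_p$ have norm $\sum_k\|f_k\|_{L^p}$. Then $G_\la:\mathcal A_1\to\mathcal A_\infty$ has norm at most $1$, and $u:\mathcal A_\infty\to\mathcal A_1$ is bounded. The entry of $G_\la uG_\la$ from mode $k-d$ to mode $k$ has kernel
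\[
\int g_k(y-y')u_d(y')g_{k-d}(y'-y'')\,dy' .
\]
This vanishes for $d=0$. It is bounded by $\|u_d\|_1$, by $C_d/|\Re p_k|$ and, integrating by parts, by $C_d/|p_k-p_{k-d}|$, where $p_k-p_{k-d}=-2id(\la+ik)-d^2$. If $|\la+ik|\le|\la|/2$ then $\Re p_k=(k+b)^2-b^2\le-|\la|^2/2$. So for each $d\neq0$ one of the last two bounds is $O(1/|\la|)$, uniformly in $k$. By dominated convergence in $d$, $\|(G_\la u)^2\|\to0$ on $\mathcal A_\infty$ as $|\la|\to\infty$. Thus $(1-G_\la u)^{-1}$ is uniformly bounded for large $\la$.

Write $\langle\cdot\rangle$ for the mean in $x$, and define $c^{(0)}=1$,
\[
2\p_xc^{(l+1)}=(\p_y-\p_x^2-u)c^{(l)},\qquad\langle c^{(l+1)}\rangle=\int_{-\infty}^y\langle uc^{(l+1)}\rangle\,dy' .
\]
The last integrand does not involve $\langle c^{(l+1)}\rangle$, and this choice of mean makes the next equation solvable. The sum $\sum_{l\le N}c^{(l)}\la^{-l}$ solves \eqref{heat} up to $\la^{-N}$ times a Schwartz function, and it tends to $1$ at $-\infty$. So it equals $m+O(|\la|^{-N})$, uniformly over all strips. By \eqref{jump0}, $r_n(a)$ decays faster than any power of $n+|a|$. Also $c^{(1)}=-\frac12\p_x^{-1}u$, and
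\[
\int\langle uc^{(2)}\rangle\,dy=\int\langle c^{(1)}(\p_y-\p_x^2-u)c^{(1)}\rangle\,dy=\tfrac14\int\langle u^2\rangle\,dy .
\]
Therefore
\begin{equation}\label{Texp}
T(\la)=1+\frac{\|u\|_2^2}{8\pi\la^2}+O(|\la|^{-3}).
\end{equation}

Next, $m_-$ has no zeros on the line $b=n/2$. For $c\ne0$, the function $f=\Re(ce^{in(x/2+ay)}m_-)$ solves $f_y=f_{xx}+2af_x+(u+\frac14n^2)f$ on $\R/4\pi\Z$. At both ends it is $C^1$-asymptotic to a nonzero sinusoid with $2n$ zeros, so by Sturm's theorem it never has a multiple zero. But a zero of $m_-$ would be a multiple zero of $f$ for a suitable $c$.

By \eqref{jump0}, none of $m_\pm,T_\pm$ vanishes on any line. All of this holds along $\tau u$, with the large $\la$ estimates uniform in $\tau\in[0,1]$. By the argument principle and continuity in $\tau$, $m$ and $T$ have no zeros in the strips, and they have logarithms there which are $O(1/|\la|)$ at both ends. Cauchy's formula gives \eqref{logrep}. Finally, for real $a$,
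\[
\log T(a)=\sum_n\int\frac{n\,\nu_n(\xi)}{(\xi-a)^2+n^2/4}\,d\xi ,
\]
and comparing with \eqref{Texp} as $a\to\infty$ gives \eqref{planch}.
\end{proof}

\subsection{Non-colliding Brownian motions}

Let $P_d(\xi)=\frac1\pi\frac d{\xi^2+d^2}$ for $d\ne0$, and $P_0=0$. Let $I_N=\{-\frac{N-1}2,-\frac{N-3}2,\dots,\frac{N-1}2\}$.

\begin{lem}\label{lem:convex}
For $N\ge1$ and $a\in\R$, the functional $u\mapsto\sum_{k\ge1}\sum_{b\in I_N}P_{k/2+b}*\nu_k(a)$ is convex on $\cD$.
\end{lem}

\begin{proof}
Let $u^a(x,y)=u(x-2ay,y)$ be supported in $|y|<Y$. Let $\mathcal U$ be the propagator from $-Y$ to $Y$ of $\psi_y=\psi_{xx}+u^a\psi$, on functions with $\psi(x+2\pi)=(-1)^{N-1}\psi(x)$. Let $\Delta$ be the determinant of its compression to the span of $e^{ibx}$, $b\in I_N$, divided by the value for $u=0$. We compute $\Delta$ in two ways.

The first is the Karlin--McGregor formula on the circle \cite{KM,HW}. The determinant $\det[e^{ibx_i}]$ is a multiple of $\prod_{i<j}\sin\frac12(x_j-x_i)$, the positive Dirichlet ground state on $\{x_1<\dots<x_N<x_1+2\pi\}$. Propagating each $e^{ibx}$ gives a solution of the $N$-particle heat equation with potential $\sum_iu^a(x_i,y)$ which vanishes on the boundary of this region. By the Andr\'eief identity and the Feynman--Kac formula,
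\[
\Delta=\mathbb E\exp\Big\{\sum_{i=1}^N\int u^a(X_i(y),y)\,dy\Big\}.
\]
Here $X$ is the stationary ground state transform, that is, $N$ Brownian motions on the circle with generator $\p_x^2$ conditioned never to collide. By H\"older's inequality $\log\Delta$ is convex in $u$.

For the second, take the solutions $e^{ibx-b^2y}m_-(x-2ay,y;a+ib)$ with $0\le b\in I_N$, together with their conjugates when $b>0$. At $y=-Y$ each equals $e^{\pm ibx-b^2y}$ plus frequencies of smaller modulus. At $y=Y$ each contains only the frequencies $\pm b$, with coefficients given by $\bS[u]$ (by $T(a)$ if $b=0$), and frequencies of larger modulus. So $\Delta$ is the product of the determinants of these blocks. For $b>0$ the determinant is $|A|^2-|B|^2=|T_+T_-|$.

By \eqref{logrep}, $\log|T(a+ib)|=\pi\sum_k(P_{k/2-b}+P_{k/2+b})*\nu_k(a)$, and on a line this formula gives the mean of the two boundary values. Summing over $b\in I_N$ shows that $\log\Delta$ is $2\pi$ times the functional in the statement.
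\end{proof}

\subsection{Proof of Thm.~\ref{thm:P}}

Let $u^j\in\cD$ converge to $u$ in $\cH$. We prove two claims.
\begin{enumerate}
\item[(a)] The measures $k\nu^j_k(\xi)\,d\xi$ on $\mathbb N\times\R$ are tight.
\item[(b)] On every compact interval, $r^j_n$ is Cauchy in measure and $\ell^j_n$ is uniformly integrable.
\end{enumerate}
Together they give a limit $r_n$, with $|r_n|<1$ a.e.\ and $\sum_nn\|\nu_n^j-\nu_n\|_1\to0$, so \eqref{planch} passes to the limit. Interlacing two sequences shows that the limit depends only on $u$, and a diagonal argument gives continuity on $\cH$. On $\cH_\gamma$ the limit agrees with \eqref{rdef}, because $\cD$ is dense there.

\smallskip
\emph{Proof of} (a). Since $P_{-d}=-P_d$, the sum $\sum_{b\in I_N}P_{k/2+b}$ reduces to $\min(k,N)$ positive Poisson kernels. Integrating the functional of Lem.~\ref{lem:convex} over $|a|\le R$ gives a convex functional
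\[
Q_{N,R}(v)=\sum_k\int w_k\,\nu_k[v]\,d\xi,\qquad0\le w_k\le\min(k,N).
\]
Here $w_k\uparrow\min(k,N)$ as $R\to\infty$, while for fixed $N,R$ one has $w_k(\xi)\le k/2$ outside a bounded set of $(k,\xi)$.

By \eqref{planch}, $0\le Q_{N,R}(v)\le\|v\|_2^2/8\pi$ on $\cD$. Convexity then makes $Q_{N,R}$ Lipschitz on $L^2$-bounded sets, with a constant independent of $N$ and $R$. So the same is true of the defect
\[
\tfrac1{8\pi}\|v\|_2^2-Q_{N,R}(v)=\sum_k\int(k-w_k)\nu_k[v]\,d\xi .
\]
Choose $v\in\cD$ close to $u$, and then $N,R$ so that the defect of $v$ is small. The defect of $u^j$ is then small for all large $j$, which proves (a).

\smallskip
\emph{Proof of} (b). We split off the tails of the potential, as is done for the $SU(1,1)$ nonlinear Fourier transform \cite{TT}. Here transfer matrices do not simply multiply, and Prop.~\ref{prop:inv} supplies a substitute.

Let $\la=a+in/2$ with $a$ in a compact interval. All $\Re p_k$ are integers, so $L_\la-u$ has inverses $R_u^\pm:e^{\pm y/2}L^2\to e^{\pm y/2}W$, which depend continuously on $(u,a)\in\cH\times\R$. Fix $Y$ and a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_c=\chi(\cdot+Y-c)$, $u^L=\chi_0(y)u$ and $u^R=\chi_0(-y)u$. For $f\in\operatorname{span}\{1,E\}\cong\C^2$ set
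\[
\tilde f=(1-\chi_1)f+R^-_{u^L}(\chi_1'f),\qquad\Psi_Lf=\chi_{-1}\tilde f-R^+_u(\chi_{-1}'\tilde f).
\]
These solve \eqref{heat} with potentials $u^L$ and $u$ respectively. Moreover $\Psi_Lf$ depends continuously on $(u,a)$, locally uniformly on the cylinder.

The map $\Psi_L$ is injective. Indeed, $\Psi_Lf=0$ implies $\tilde f\in e^{y/2}W$, hence $\tilde f=0$ by Prop.~\ref{prop:inv}, hence $f=0$.

If $u\in\cD$, both solutions are bounded, $\tilde f-f\to0$ at $+\infty$, and $\Psi_Lf-\tilde f\to0$ at $-\infty$. So $\Psi_Lf$ is asymptotic to $\bS[u^L]^{-1}f$ at $-\infty$. Exchanging the two ends, and $R^+$ with $R^-$, gives an injective map $\Psi_R$ with the same continuity, such that for $u\in\cD$ the solution $\Psi_Rf$ is bounded and asymptotic to $\bS[u^R]f$ at $+\infty$. Therefore
\begin{equation}\label{factor}
\bS[u^j]=\bS[u^{j,R}]\,\bM^j\,\bS[u^{j,L}],\qquad\text{where}\quad\Psi^j_L=\Psi^j_R\,\bM^j .
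\end{equation}
The limits $\Psi_L,\Psi_R$ are injective, so $\bM^j$ converges to an invertible matrix, uniformly in $a$.

Matrices of this form act on the unit disc by hyperbolic isometries,
\[
\bS(w)=\frac{B+\bar Aw}{A+\bar Bw}=\frac{\bar A}A\,\frac{w-r}{1-\bar rw},
\]
and \eqref{factor} gives
\begin{equation}\label{mob}
\bS[u^{j,L}](r_n^j)=(\bM^j)^{-1}(r_n^{j,R}).
\end{equation}
As $Y\to\infty$ the tails $u^{j,L},u^{j,R}$ tend to $0$ in $L^2$, uniformly in $j$. By \eqref{planch}, $\ell_n^{j,L}$ and $\ell_n^{j,R}$ tend to $0$ in $L^1$ of our interval. By \eqref{logrep} and the weak $(1,1)$ bound for the Hilbert transform, $A^{j,L}\to1$ in measure. Both limits are uniform in $j$.

So for large $Y$, \eqref{mob} shows that $r_n^j$ is close in measure to the convergent sequence $(\bM^j)^{-1}(0)$. Hence $r_n^j$ is Cauchy in measure. Finally, the hyperbolic distance from $0$ to $r$ lies between $\ell$ and $2\ell$, so \eqref{mob} gives $\ell_n^j\le2\ell_n^{j,L}+2\ell_n^{j,R}+C_Y$. This proves uniform integrability.\qed

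\section{Derivation of the asymptotics}\label{sec:asy}

\subsection{The model problem}

Call a function $f$, analytic in $\C\setminus\R$, \emph{admissible} if $|f(z)|^2\le C(1+|z|^2)/|\Im z|$ and $f$ belongs, on each half-plane, to the Hardy space $H^{3/2}$ transported from the disc. Write
\[
\cC_0J(z)=\frac1{2\pi i}\int J(\xi)\Big(\frac1{\xi-z}-\frac\xi{1+\xi^2}\Big)d\xi .
\]

\begin{lem}\label{lem:herg}
If $|\Re J|\le K$ and $|\Im J|\le\frac\pi2$, then $F=\exp\cC_0J$ is admissible with bounds depending only on $K$, and $|F(-i)|\ge e^{-K/2}$.
\end{lem}

\begin{proof}
The real part of $\cC_0(\Re J)$ and the imaginary part of $\cC_0(i\Im J)$ are $\pm\frac12$ times Poisson integrals. So $F=F_1F_2$, with $|F_1|^{\pm1}\le e^{K/2}$, $\Re F_2^2\ge0$ and $|F_2(\pm i)|=1$. A function on the disc with nonnegative real part and modulus $1$ at the origin is bounded by $C/(1-|w|)$, and has bounded $H^{3/4}$ norm by Kolmogorov's theorem. Apply this to $F_2^2$.
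\end{proof}

The following is the parabolic cylinder model of \cite{Its}, in scalar form. Fix $|\rho|<1$, and put $\nu=-\frac1{2\pi}\log(1-|\rho|^2)$, $w=\sqrt2e^{i\pi/4}z$ and
\begin{equation}\label{cdef}
c=-\frac{e^{\pi\nu/2}\,\Gamma(1-i\nu)}{\sqrt{2\pi}}\,\rho,\qquad\text{so that }|c|^2=\nu .
\end{equation}
Define
\[
(\phi_1,\phi_2)(z)=
\begin{cases}
e^{w^2/4}\big(D_{i\nu}(w),\ cD_{i\nu-1}(w)\big),&\Im z<0,\\
e^{-\pi\nu}e^{w^2/4}\big(D_{i\nu}(-w),\ -cD_{i\nu-1}(-w)\big),&\Im z>0 .
\end{cases}
\]
By the classical asymptotics of $D_p$ \cite[\S16.5]{WW}, $\phi_1$ and $\phi_2$ are bounded, and
\begin{equation}\label{phias}
\phi_1(z)=(\sqrt2e^{i\pi/4})^{i\nu}z^{i\nu}(1+o(1)),\qquad w\phi_2/\phi_1\to c\qquad\text{as }z\to\pm i\infty,
\end{equation}
with principal powers. For real $z$ we have $\bar w=-iw$. Hence the connection formula
\[
D_p(w)=e^{i\pi p}D_p(-w)+\frac{\sqrt{2\pi}}{\Gamma(-p)}e^{i\pi(p+1)/2}D_{-p-1}(-iw),
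\]
with $p=i\nu$ and $p=i\nu-1$, gives $\phi_{1+}=\phi_{1-}+\rho e^{iz^2}\bar\phi_{2-}$ and $\phi_{2+}=\phi_{2-}+\rho e^{iz^2}\bar\phi_{1-}$. So for $|\omega|=1$ and $\kappa\in\C$, the function $\Phi_\kappa=\kappa\phi_1+\bar\kappa\omega\phi_2$ solves
\begin{equation}\label{model}
f_+=f_-+\rho\,\omega\,e^{iz^2}\bar f_-\quad\text{on }\R .
\end{equation}

Let $f^*(z)=\overline{f(\bar z)}$ and $[f,g]=fg^*-f^*g$. If $f_+=f_-+\alpha\bar f_-$ and $g_+=g_-+\alpha'\bar g_-$, a direct computation gives
\begin{equation}\label{wr}
[f,g]_+-[f,g]_-=2\Re\big((\alpha-\alpha')\bar f_-\bar g_-\big).
\end{equation}
In particular $[\Phi_1,\Phi_i]$ is entire and bounded, and by \eqref{phias} it equals $-2ie^{-\pi\nu/2}$. By Cramer's rule, any $f$ can be written as
\begin{equation}\label{cramer}
f=Z_1\Phi_1+Z_2\Phi_i,\qquad Z=(Z_1,Z_2)=\frac{\big([f,\Phi_i],\,-[f,\Phi_1]\big)}{[\Phi_1,\Phi_i]},\qquad Z^*=Z .
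\end{equation}

\begin{lem}\label{lem:model}
Every admissible solution of \eqref{model} equals $\Phi_\kappa$ for some $\kappa\in\C$.
\end{lem}

\begin{proof}
$Z$ is in $H^{3/2}$ on each side and has no jump, so it is entire. The mean of $|Z|$ over the circle $|z|=R$ is $O(R^{1/2})$. So $Z$ is constant, and it is real because $Z^*=Z$.
\end{proof}

\subsection{Rescaling at the stationary point}

Let $t_j\to\infty$. Choose data in $\cD$ converging to $u(0)$ so fast that their solutions at time $t_j$ differ from $u(t_j)$ by $o(1)$ in $L^2$. It suffices to prove the theorems along a subsequence, for the profiles of these approximations.

From now on $t=t_j$, and $u$, $U_n$, $m$, $J$ refer to the $j$-th approximation at time $t_j$. Its reflection coefficients at time $0$ are $r_n^j$, while $r_n,\nu_n,\ell_n$ are those of the original data. Constants do not depend on $j$.

Fix $n$ and let $\ep=(12nt)^{-1/2}$. By Thm.~\ref{thm:P} and \eqref{Jbd}, $r^j_n\to r_n$ and $\ell_n^j\to\ell_n$ in $L^1(da/(1+a^2))$. Together with continuity of translations, this shows that the integral
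\begin{equation}\label{leb}
\int\Big(|r_n^j(a_0+\ep\xi)-r_n(a_0)|+|\ell^j_n(a_0+\ep\xi)-\ell_n(a_0)|\Big)\frac{d\xi}{1+\xi^2}
\end{equation}
tends to $0$ in $L^1(da_0/(1+a_0^2))$. After passing to a subsequence, it tends to $0$ for all $n$ and a.e.\ $a_0$. Fix such an $a_0$ with $\rho=r_n(a_0)$ in the open disc, and set
\[
\la_0=a_0+\tfrac{in}2,\quad y_0=12ta_0,\quad s=2n\ep(y-y_0),\quad\beta=2na_0y-(12na_0^2-n^3)t,\quad\vt=nx+\beta .
\]
Then
\begin{equation}\label{phase}
e^{-i\theta_n(a_0+\ep\xi)}=\omega\,e^{i(\xi-s/2)^2},\qquad\omega=e^{-i\vt-is^2/4}.
\end{equation}

Let $H(\la)$ be $\cC[J](\la)$ with the integral over the line $b=n/2$ omitted. By \eqref{Jbd}, Cauchy--Schwarz and \eqref{planch},
\begin{equation}\label{Hbd}
|H(\la)|\le C\sum_k\Big(\|\nu^j_k\|_1+\langle k-n\rangle^{-1/2}\|\nu^j_k\|_1^{1/2}\Big)\le C\qquad\text{for }|b-\tfrac n2|\le\tfrac14 .
\end{equation}
Since $H$ is analytic there, $H'$ is bounded near the line. So on the scale $\ep$ all the other lines contribute only a constant factor to $m$.

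\begin{lem}\label{lem:blow}
Let $f(z)=m(x,y;\la_0+\ep z)$.
\begin{enumerate}
\item[(1)] Uniformly in $(x,y)$, and locally uniformly in $z\notin\R$, one has $\big|\log|f(z)|\big|=o(1/\ep)$ and $|f(z)|\le C|f(-i)|$.
\item[(2)] Let $(x,y)$ vary with $j$ so that $s$ and $e^{i\vt}$ are fixed. If $N_j>0$ and $f/N_j$ converges locally uniformly off $\R$, then the limit is $\Phi_\kappa(z-s/2)$ for some $\kappa\in\C$, with $\omega$ as in \eqref{phase}.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\big|\log|f|\big|\le C+C\int\ell_n^j(a)(\ep+|a-a_0|)^{-1}da$. In the bound \eqref{Jbd} for $\ell_n^j$, the square root contributes $O(\ep^{-1/2})$. The other term contributes $o(1/\ep)$, because $\nu_n^j$ converges in $L^1$.

Split $J_n(a_0+\ep\xi)=J'+J''$, where $J'$ is the restriction to $\mathcal G=\{\xi:\ell_n^j(a_0+\ep\xi)\le\ell_n(a_0)+1\}$. Since \eqref{leb} tends to $0$, both $J''$ and $1-\mathbf 1_{\mathcal G}$ tend to $0$ in $L^1(d\xi/(1+\xi^2))$, uniformly in $(x,y)$. Now
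\[
f=c_*Fe^{\mathcal R},\qquad F=\exp\cC_0J',\qquad\mathcal R(z)=\cC_0J''(z)+H(\la_0+\ep z)-H(\la_0),
\]
with $c_*\ne0$ independent of $z$. Lem.~\ref{lem:herg} applies to $F$. Also $\mathcal R\to0$ locally uniformly off $\R$, and $\mathcal R_-\to0$ locally in measure, by the weak $(1,1)$ bound. This proves (1), and shows in (2) that $c_*/N_j$ is bounded.

By \eqref{jump}, $\tilde F=c_*F/N_j$ satisfies
\[
\tilde F_+=\tilde F_-+\mathbf 1_{\mathcal G}\,r^j_n\,e^{-i\theta_n}e^{-2i\Im\mathcal R_-}\,\overline{\tilde F_-}.
\]
The coefficient is bounded by $1$ and converges locally in measure to $\rho\omega e^{i(\xi-s/2)^2}$. The functions $\tilde F$ are uniformly admissible and have the same limit as $f/N_j$, so their boundary values converge weakly in $L^{3/2}(d\xi/(1+\xi^2))$. Pass to the limit and apply Lem.~\ref{lem:model}.
\end{proof}

We now recover $u$ from $m$. Let $M_j(a_0)=\ep^{-1}\int_{|s|\le3}u^2\,dx\,dy$.

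\begin{prop}\label{prop:local}
Any subsequence along which $M_j(a_0)$ is bounded has a further subsequence for which there are $N_j>0$ and $\kappa\ne0$ such that
\begin{gather}
U_n(t,a_0+\ep s/2)\rightharpoonup\sqrt{2n}\,e^{-i\pi/4}\,\bar c\,\kappa/\bar\kappa\quad\text{weakly in }L^2(-1<s<1),\label{weak}\\
m(x,y_0;\la_0-i\ep)/N_j=\kappa\phi_1(-i)+\bar\kappa e^{-i\vt}\phi_2(-i)+o(1)\quad\text{uniformly in }x.\label{kap}
\end{gather}
\end{prop}

\begin{proof}
\emph{Only two modes matter.} Let $\la=\la_0+\ep z$, with $z$ in a compact subset of $\C\setminus\R$. Put
\[
P=|m_0|+|m_{-n}|,\quad P^\perp=\sup_x|m-m_0-m_{-n}e^{-inx}|,\quad P^*(y)=\sup_{y'}e^{-|y-y'|/4}(P+P^\perp)(y').
\]
By Lem.~\ref{lem:blow}(1), $P+P^\perp=e^{o(1/\ep)}$ uniformly in $y$. The part of $G_\la$ acting on the modes $k\ne0,-n$ has a kernel with $L^2_x$ norm at most $C(1+|y|^{-1/4})e^{-|y|/2}$. Apply this part to $um$ and use Cauchy--Schwarz. The $L^2$ norm of $u$ on $|s|\le3$ is $O(\sqrt\ep)$, and at points with $|s|\le2$ the rest of the cylinder contributes $O(e^{-c'/\ep})$ for some $c'>0$. So
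\[
P^\perp\le C\sqrt\ep\,P^*\qquad\text{for }|s|\le2 .
\]
The equations for the other two modes give $|\p_yP|\le C(\ep+\|u(\cdot,y)\|_2)P^*$. Also $P^*(y')\le e^{|y-y'|/4}P^*(y)$. Hence, for $|s|\le1$ and $|s'|\le2$,
\[
e^{-|y-y'|/4}(P+P^\perp)(y')\le P(y)+C\sqrt\ep\,P^*(y).
\]
This also holds for $|s'|>2$, where the left side is $O(e^{-c'/\ep})$. Taking the supremum over $y'$ gives $P^*\le2P$, and so $P^\perp\le C\sqrt\ep\,P$ for $|s|\le1$.

\smallskip
\emph{The limiting Dirac system.} Let $N_j$ be the value of $P(y_0)$ at $z=-i$, and set
\[
\mu_1=m_0/N_j,\qquad\mu_2=m_{-n}e^{i\beta}/N_j,\qquad q(s)=u_n(y)e^{-i\beta}/(2n\ep).
\]
From the definitions,
\begin{equation}\label{Uq}
U_n(t,a_0+\ep s/2)=2\sqrt n\,e^{-is^2/4}q(s).
\end{equation}
Since $u$ has mean zero and $p_{-n}=2in(a_0+\ep z)$, equation \eqref{heat} gives
\begin{equation}\label{dirac}
\p_s\mu_1=q\mu_2,\qquad\p_s\mu_2=-iz\mu_2+\bar q\mu_1
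\end{equation}
on $|s|\le1$, up to errors bounded by $C\ep^{-1/2}\|u(\cdot,y)\|_2(|\mu_1|+|\mu_2|)$. By hypothesis $\ep^{-1}\|u(\cdot,y)\|_2$ is bounded in $L^2(ds)$, and hence so is $q$.

Gronwall's inequality bounds $\mu$ at $z=-i$. Lem.~\ref{lem:blow}(1) then bounds it locally uniformly in $z$, and the equations make it equicontinuous in $s$. Along a subsequence, $q$ converges weakly and $\mu$ converges locally uniformly. We keep the same names for the limits. They solve \eqref{dirac} exactly, $\mu\not\equiv0$, and $m/N_j=\mu_1+\mu_2e^{-i\vt}+o(1)$.

\smallskip
\emph{Identification.} Any value of $e^{i\vt}$ can be obtained by choosing $x$. So Lem.~\ref{lem:blow}(2) gives
\[
\mu_1+\mu_2e^{-i\vt}=\kappa\,\phi_1(z-\tfrac s2)+\bar\kappa\,e^{-i\vt-is^2/4}\phi_2(z-\tfrac s2),\qquad\kappa=\kappa(s,\vt),
\]
and $\kappa$ is continuous by \eqref{cramer}. Dividing by $\phi_1(z)$ and letting $z\to-i\infty$ shows that $\kappa=\kappa_0(s)+\kappa_1(s)e^{-i\vt}$. Thus
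\[
\mu_1=\kappa_0\phi_1+\bar\kappa_1e^{-is^2/4}\phi_2,\qquad\mu_2=\kappa_1\phi_1+\bar\kappa_0e^{-is^2/4}\phi_2,
\]
with $\phi_1,\phi_2$ evaluated at $z-s/2$. Insert this in \eqref{dirac}, divide by $\phi_1(z)$, and let $z\to-i\infty$ in the sense of distributions in $s$, using \eqref{phias}. The term of order $z$ in the second equation gives $\kappa_1=0$. The first equation then shows that $\kappa_0$ is a constant $\kappa$, which is nonzero since $\mu\not\equiv0$. Finally the second equation gives
\[
\bar q\,\kappa=\bar\kappa\,e^{-is^2/4}\,c\,e^{i\pi/4}/\sqrt2 .
\]
With \eqref{Uq} this proves both claims.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:L2}}\label{sec:pfL2}

Let $V_n(a)=\int_{-1}^1(1-|s|)\,U_n(t,a+\ep s/2)\,ds$. By \eqref{weak} and \eqref{cdef}, for every $K$,
\[
\mathbf 1_{M_j\le K}\big(|V_n|-\sqrt{2n\nu_n}\big)\longrightarrow0\quad\text{a.e.}
\]
By Fubini, $\int M_j(a)\,da=3\|u\|_2^2$, so $\{M_j>K\}$ has measure at most $C/K$. Hence $|V_n|\to\sqrt{2n\nu_n}$ locally in measure, and Fatou's lemma gives $\liminf\|V_n\|_2^2\ge2n\int\nu_n$.

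On the other hand $\|V_n\|_2\le\|U_n\|_2$. By conservation of the $L^2$ norm and \eqref{planch},
\[
\sum_{n\ge1}\|U_n\|_2^2=\frac1{4\pi}\|u\|_2^2\longrightarrow\sum_{n\ge1}2n\int\nu_n .
\]
So both $\|V_n\|_2^2$ and $\|U_n\|_2^2$ tend to $2n\int\nu_n$, and the tails of the sum over $n$ are uniformly small. In particular $|V_n|\to\sqrt{2n\nu_n}$ in $L^2$.

The map $U_n\mapsto V_n$ is the Fourier multiplier $(\sin(\ep\xi/4)/(\ep\xi/4))^2$. Therefore $\|U_n\|_2^2-\|V_n\|^2_2\to0$ implies
\[
\int\min(1,\ep^2\xi^2)\,|\mathcal FU_n(\xi)|^2d\xi\longrightarrow0 .
\]
This gives \eqref{slow}. It also gives $\|U_n-V_n\|_2\to0$, and hence \eqref{amp}.\qed

\subsection{Proof of Thm.~\ref{thm:ZM}}

It remains to find the argument of $\kappa$ in \eqref{kap}. Choose the approximations to converge in $\cH_\gamma$, and so fast that $|r^j_k(a)-r_k(a)|\le1/t_j$ for $k,|a|\le j$. By H\"older continuity of $r_n$,
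\begin{equation}\label{hold}
|r_n^j(a_0+\xi)-\rho|\le C(|\xi|+\ep)^\eta,\qquad|\xi|\le1 .
\end{equation}
Take $y=y_0$ and an arbitrary sequence $x=x_j$. Each $J_k$ is now locally bounded, uniformly in $j$. So by Lem.~\ref{lem:herg} and the estimate \eqref{Hbd}, which also controls the distant part of the line itself, near any bounded part of the line $b=k/2$ we have
\begin{equation}\label{locbd}
|m|\le C|b-k/2|^{-1/2},\qquad\|m_\pm\|_{L^{3/2}}\le C .
\end{equation}

\emph{The macroscopic limit.} We claim that off the lines
\[
m(\la)\longrightarrow\delta(\la):=\exp\cC\big[-2\pi\nu\mathbf 1_{(-\infty,a_0)}\big](\la).
\]
Along a subsequence each $J_k$ has a local weak-$*$ limit $J^\infty_k$, with $|\Im J_k^\infty|\le\frac\pi2$. By \eqref{Jbd} and Thm.~\ref{thm:P}, $m\to m^\infty=\exp\cC[J^\infty]$ off the lines. For analytic functions obeying \eqref{locbd}, pointwise convergence off the line implies weak convergence of the boundary values in $L^{3/2}_{\rm loc}$, by Green's formula and dominated convergence.

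On the $k$-th line, $e^{-i\theta_k}$ is a unimodular constant times $e^{12ikt(a-a_0)^2}$. For $a>a_0$, therefore, $e^{-i\theta_k}\bar m_-$ extends analytically above the line, obeys \eqref{locbd} there, and tends to $0$. So it tends to $0$ weakly, and \eqref{jump} gives $m^\infty_+=m^\infty_-$. For $a<a_0$, rewrite \eqref{jump} as
\[
(1-|r^j_k|^2)m_-=m_+-r^j_ke^{-i\theta_k}\bar m_+
\]
and argue below the line, to get $m_+^\infty=(1-|r_k|^2)m_-^\infty$. Since $m_+^\infty=e^{J_k^\infty}m_-^\infty$, this identifies $J^\infty$ and proves the claim.

Let $\nu=\nu_n(a_0)$. We have $\int_{-1}^0\frac{d\xi}{\xi-\zeta}=\log\frac\zeta{1+\zeta}$, and $\nu_n$ is H\"older continuous. So $\delta(\la_0+\zeta)\zeta^{-i\nu}$ has a limit $\delta_0\ne0$ as $\zeta\to0$ along the imaginary axis, the same from both sides. Taking the imaginary part of the exponent of $\delta$ gives $\arg\delta_0=-\Xi_n(a_0)$. Put $\kappa_t=\delta_0(\sqrt2e^{i\pi/4}/\ep)^{-i\nu}$. Its modulus does not depend on $t$, and
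\begin{equation}\label{argk}
2\arg\kappa_t=-2\Xi_n(a_0)-\nu\log(24nt).
\end{equation}

\emph{From the macroscopic scale to the scale $\ep$.} Let $f(\zeta)=m(\la_0+\zeta)$ for $|\zeta|\le\frac14$. Define $Z(\zeta)$ by \eqref{cramer}, with $\omega=e^{-i\vt}$ and with $\Phi_1,\Phi_i$ evaluated at $\zeta/\ep$. By the claim and \eqref{phias}, $f(\pm id)-\Phi_{\kappa_t}(\pm id/\ep)$ tends to $0$ when $j\to\infty$ and then $d\to0$. Hence
\begin{equation}\label{Zmac}
\lim_{d\to0}\limsup_{j\to\infty}\big|Z(-id)-(\Re\kappa_t,\Im\kappa_t)\big|=0 .
\end{equation}
By \eqref{wr}, \eqref{cramer} and \eqref{hold}, the jump $D=Z_+-Z_-$ satisfies
\[
|D(\xi)|\le C(|\xi|+\ep)^\eta|Z_-(\xi)| .
\]
By \eqref{locbd} and Cauchy's formula, $D$ is bounded in $L^1(-\frac14,\frac14)$, and $Z$ is the Cauchy integral of $D$ over this interval plus an analytic function which is uniformly bounded on $|\zeta|\le\frac18$.

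Fix $p>1/\eta$. Let $\chi$ be a smooth cutoff equal to $1$ on $(-d_0,d_0)$ and supported in $(-2d_0,2d_0)$, with $d_0<\frac1{16}$. The Cauchy transform is bounded on $L^p$, and its commutator with $\chi$ has a bounded kernel. So
\[
\|\chi Z_-\|_p\le C_p(2d_0+\ep)^\eta\|\chi Z_-\|_p+C(d_0).
\]
The left side is finite, since $Z_-$ is continuous. For small $d_0$ it is therefore bounded uniformly in $j$. By H\"older's inequality, for $\ep\le d\le d_0$,
\[
|Z(-i\ep)-Z(-id)|\le Cd+C\int_{-d_0}^{d_0}\frac{d\,(|\xi|+\ep)^{\eta-1}}{|\xi|+d}\,|Z_-(\xi)|\,d\xi\le Cd^{\,\eta-1/p}.
\]
Together with \eqref{Zmac}, this shows that uniformly in $x$
\[
m(x,y_0;\la_0-i\ep)=\kappa_t\phi_1(-i)+\bar\kappa_te^{-i\vt}\phi_2(-i)+o(1).
\]

\emph{Conclusion.} The numbers $\phi_1(-i)$ and $\phi_2(-i)$ are not both zero, since $[\Phi_1,\Phi_i]\ne0$. Comparing with \eqref{kap} gives $\kappa_t/\bar\kappa_t\to\kappa/\bar\kappa$ along every subsequence provided by Prop.~\ref{prop:local}. By \eqref{cdef} and \eqref{argk},
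\[
\sqrt{2n}\,e^{-i\pi/4}\,\bar c\,\kappa_t/\bar\kappa_t=\sqrt{2n\nu}\,e^{i\Omega_n(a_0)-i\nu\log(24nt)} .
\]
As in Sec.~\ref{sec:pfL2}, it follows from \eqref{weak} that $V_n-\sqrt{2n\nu_n}\,e^{i\Omega_n-i\nu_n\log(24nt)}\to0$ locally in measure. Since $|V_n|$ converges in $L^2$, the difference tends to $0$ in $L^2$. We already know that $\|U_n-V_n\|_2\to0$ and that the tails in $n$ are uniformly small, so the theorem follows.\qed

\appendix

\section{Absence of bound states}\label{app}

We prove Prop.~\ref{prop:inv}. The ordering of growth rates by numbers of zeros is the principle behind the Floquet theory of scalar parabolic equations \cite{CLM}.

The inverse of $L_\la+\sigma:W\to L^2$ is convolution with an $L^2$ kernel, because $\sum_k|\Re p_k+\sigma|^{-1}<\infty$. So $W$ embeds in the continuous functions vanishing at infinity, and multiplication by $u$ is compact from $W$ to $L^2$. It is therefore enough to prove injectivity.

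\subsection{Compactly supported potentials}

Let $u\in\cD$, and suppose $0\ne m\in W$ is in the kernel. After the shear $x\mapsto x-2ay$ we may assume $a=0$. Then $\psi=e^{ibx+(\sigma-b^2)y}m$ is a smooth solution of $\psi_y=\psi_{xx}+u\psi$. For large $\pm y$ it is a sum of terms $c_k^\pm e^{i(k+b)x-(k+b)^2y}$. Neither sum vanishes, by forward and backward uniqueness.

Since $m\in L^2$, only terms with $(k+b)^2<b^2-\sigma$ occur near $-\infty$, and only terms with $(k+b)^2>b^2-\sigma$ near $+\infty$. So the dominant values $\alpha_\pm$ of $|k+b|$ at the two ends satisfy $\alpha_-<\alpha_+$. We show that this is impossible.

If $2b\in\Z$, replace $\psi$ by its real or imaginary part, whichever is nonzero. It has $4\alpha_\pm$ zeros on $\R/4\pi\Z$ for large $\pm y$. This contradicts Sturm's theorem.

If $2b\notin\Z$ we count zeros on average. Let $h$ be the positive periodic solution of the same equation which equals $1$ near $-\infty$. Put $f=\Re(e^{i\vt}\psi/h)$ and $g=\p_x\arctan(f/\delta)$, for $\vt\in\T$ and $\delta>0$. Then
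\[
g_y=g_{xx}+(vg)_x,\qquad v=\frac{2h_x}h+\frac{2ff_x}{\delta^2+f^2},
\]
so $|g|_y\le|g|_{xx}+(v|g|)_x$ by Kato's inequality. Translating $x$ by $2\pi$ amounts to translating $\vt$, so averages over $\vt$ are periodic in $x$. Hence $\frac1{2\pi}\int_0^{2\pi}\!\int_0^{2\pi}|g|\,d\vt\,dx$ is non-increasing in $y$. If $\psi(\cdot,y)$ has no zeros, this quantity tends to $\int_0^{2\pi}|\Im(\psi_x/\psi)|\,dx$ as $\delta\to0$.

The numbers $|k+b|$ are now distinct, so a single term dominates at each end. Thus $\psi$ has no zeros for large $|y|$, and the last integral tends to $2\pi\alpha_\pm$ as $y\to\pm\infty$. This gives $\alpha_+\le\alpha_-$, a contradiction.

\subsection{General potentials}

Fix $\sigma$, and let $\Sigma$ be the open horizontal strip containing $\la$ on which all $\Re p_k+\sigma\ne0$. Then $K(\la)=u(L_\la+\sigma)^{-1}$ is an analytic family of compact operators on $L^2$.

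First, $1-K(a+ib)$ is invertible for large $a$. Otherwise, after shearing, there are $a\to\infty$ and $m^a\in W$ with $\|m^a\|_\infty=1$ and $(L_{ib}+\sigma)m^a=u^am^a$. The $m^a$ are bounded in $W$, so a subsequence converges in $L^2_{\rm loc}$. Since $u$ has mean zero, $u^a\rightharpoonup0$ by the Riemann--Lebesgue lemma. So $u^am^a\rightharpoonup0$ in $L^2$, with uniformly small tails. Convolving with an $L^2$ kernel gives $m^a\to0$ uniformly, a contradiction.

By the analytic Fredholm theorem, $1-K$ is invertible outside a discrete subset of $\Sigma$, and in particular on a small circle around $\la$. Let $u^j\in\cD$ converge to $u$, with corresponding operators $K^j$. The inverses $(1-K^j)^{-1}$ are analytic on all of $\Sigma$ by the previous subsection, and for large $j$ they are uniformly bounded on the circle. By the maximum principle they are uniformly bounded at $\la$. Hence $1-K(\la)$ is invertible.\qed

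\end{document}
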